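\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\A}{\mathcal A}
\newcommand{\Her}{\mathcal H}
\newcommand{\sm}{\setminus}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}

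\title[Rotation domains of non-Herman type]{Rotation domains of non-Herman type have Jordan boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Douady and Sullivan conjectured that every Siegel disk of a rational map is a Jordan domain. We prove this for every rotation number that fails Herman's arithmetic condition, with no hypothesis on the degree or on the critical orbits. The same conclusion holds for Herman rings, and for transcendental meromorphic functions with finitely many singular values. For the latter class, the hypothesis on the rotation number is also necessary. The proof uses no renormalization. It starts from the hyperbolic area estimate that recently served to exclude bounded-orbit wandering domains.
\end{abstract}
\maketitle

\section{Introduction}

Let $g$ be a rational map of degree at least two, or a transcendental entire or meromorphic function with finitely many singular values. We call such a map \emph{of finite type}. A Fatou component $U$ of period $p$ is a \emph{rotation domain} if $g^p\colon U\to U$ is conformally conjugate to an irrational rotation $\zeta\mapsto e^{2\pi i\alpha}\zeta$ of a disk or an annulus. It is then a \emph{Siegel disk} or a \emph{Herman ring}, with \emph{rotation number} $\alpha$. Boundaries are taken in $\Chat$.

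We write $\Her$ for the set of \emph{Herman numbers}: those irrational $\alpha$ for which every analytic circle diffeomorphism with rotation number $\alpha$ is analytically linearizable. Yoccoz's arithmetic description of $\Her$ is recalled in Subsection~\ref{SSec:Arith}. Our main result is as follows.

\begin{maintheorem}[Jordan boundaries]\label{thm:A}
Let $U$ be a rotation domain of period $p$ of a map $g$ of finite type, and assume that its rotation number is not in $\Her$. Then every component of $\partial U$ is a Jordan curve. The map $g^p$ is defined and injective near this curve, and is topologically conjugate on it to an irrational rotation. In particular, $U$ is bounded if $g$ is transcendental.
\end{maintheorem}

Thus the Douady--Sullivan conjecture holds for all rational maps at every rotation number outside $\Her$. For transcendental functions, Theorem~\ref{thm:A} is the best possible statement of its kind.

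\begin{maintheorem}[The arithmetic condition is optimal]\label{thm:B}
For an irrational number $\alpha$, the following are equivalent:
\begin{enumerate}
\item $\alpha\notin\Her$;
\item every Siegel disk with rotation number $\alpha$, of every transcendental entire or meromorphic function of finite type, is a Jordan domain.
\end{enumerate}
\end{maintheorem}

\begin{remark}
We do not settle the Douady--Sullivan conjecture for $\alpha\in\Her$. This set has full measure, although every interval contains uncountably many Brjuno numbers outside it. By Theorem~\ref{thm:B}, a proof for $\alpha\in\Her$ must use more than the finiteness of the singular set, which is the only global property used here.
\end{remark}

The proof compares $U$ with larger domains on which the map is almost a rotation, one for each exceptionally good rational approximation of $\alpha$. A change of coordinates between two such domains can stretch a small set. However, it also pushes all of $U$ inwards, by an amount comparable to the largest possible stretching. Small neighborhoods of a prime end therefore have bounded hyperbolic diameter in each of the domains, and this forces them to shrink to a point.

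Section~\ref{Sec:Prelim} contains a reduction to a model map, uniform estimates in the hyperbolic metric, and the arithmetic we need. The almost linearizing charts are constructed and compared in Section~\ref{Sec:Charts}. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Sections~\ref{Sec:A} and~\ref{Sec:B}.

\subsection{Some history of the question}
Ye~\cite{Ye} recently reproved Sullivan's no-wandering-domain theorem by observing that finitely many punctures cost only a bounded amount of hyperbolic area. Drach, Pardo-Sim\'on and U\v{c}akar~\cite{DPU}, Prochorov, Rempe and Waterman~\cite{PRW}, and Ye~\cite{Ye2} used this idea to show that a wandering domain of a transcendental entire function cannot have a bounded orbit. Once wandering is excluded, one wants to describe the periodic components, and the least understood of these are the rotation domains.

The conjecture that Siegel disks of rational maps are Jordan domains dates from the early 1980s; see~\cite{Dou,Rog}, and~\cite{YZZ} for a recent account. For rotation numbers of bounded type, it was proved by Douady and Herman for quadratic polynomials, by Zakeri for cubics, by Shishikura for polynomials, and by Zhang~\cite{Zh11} for rational maps. Petersen and Zakeri~\cite{PZ} treated almost every rotation number for quadratic polynomials, and Zhang~\cite{Zh14} did so for all polynomials. These results rest on surgery, and all the rotation numbers involved belong to $\Her$.

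Outside $\Her$ the picture is different. Some quadratic Siegel disks have smooth boundaries~\cite{ABC}, and others are Jordan domains of very low regularity~\cite{BC07}. No local argument can give the Jordan property: Ch\'eritat~\cite{Che} found univalent maps with a relatively compact Siegel disk bounded by a pseudo-circle.

The closest predecessors of Theorem~\ref{thm:A} are due to Cheraghi~\cite{Cher} and to Shishikura and Yang~\cite{SY}. Using near-parabolic renormalization, they proved the Jordan property for quadratic polynomials with rotation number of high type, whether or not it lies in $\Her$. Dudko and Lyubich~\cite{DL} obtained a priori bounds for all neutral quadratic polynomials. Dudko, Luo and Zhang~\cite{DLZ} developed multicritical bounds and deduced that polynomial Siegel disks have Brjuno rotation numbers. Such bounds may offer another route to the polynomial case of Theorem~\ref{thm:A}. For general rational maps and for transcendental functions, we know of no earlier result on the Jordan property that covers the non-Herman numbers.

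\subsection*{Sources of the ideas}
Lemma~\ref{lem:area} is a finite-time version of the area inequality of~\cite{Ye,DPU,PRW}. Lemma~\ref{lem:decay} combines the Wiman--Valiron method with Fatou's proof that a parabolic basin contains a singular value. The growth of conformal radii in Lemma~\ref{lem:brjuno} is in the spirit of~\cite{Yoc95,BC04}. The comparison of depths with Yoccoz's functions $h_n$ follows the pattern of~\cite{Yoc02,Cher,SY}.

\section{Preliminaries}\label{Sec:Prelim}

Hyperbolic metrics have curvature $-1$, and $\A_V(W)$ denotes the area of $W$ in the metric of $V$.

\subsection{A model for one boundary component}\label{SSec:Model}
Let $U$ be a rotation domain of period $p$, and put $F=g^p$. There is a finite set $S$ with the following property.
\begin{itemize}
\item[$(*)$] The map $F$ is a covering over the complement of $S$. If a simply connected hyperbolic domain $V$ contains at most one point of $S$, then all components of $F^{-1}(V)$ are simply connected.
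\end{itemize}
For $p=1$, this follows from the classification of coverings of a punctured disk, which also shows that each component contains at most one preimage of the singular value. The general case follows by induction, with $S$ consisting of the singular values of $g$ and their first $p-1$ images.

Fix a component of $\partial U$. Choose a linearizing coordinate $\zeta$ on $U$ in which this component corresponds to $|\zeta|=1$. This may replace $\alpha$ by $-\alpha$, which does not affect membership in $\Her$. Let $\Gamma=\{|\zeta|=r_0\}$ be an invariant curve in $U$, and put $A=\{r_0<|\zeta|<1\}$. Let $Y_{-1}$ be the side of $\Gamma$ containing $A$, and let $Y_0$ be the component of $F^{-1}(Y_{-1})$ containing $A$.

Since $F(\Gamma)=\Gamma$, we have $Y_0\subset Y_{-1}$. Since $Y_{-1}$ meets the Julia set, some orbit passes from $Y_{-1}$ to the other side of $\Gamma$. Hence $Y_0$ is not dense in $Y_{-1}$.

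Glue $\D$ to $Y_{-1}$ along $A$ by means of $\zeta$; for a Siegel disk this changes nothing. The result is a Riemann sphere. On the domain $X_0$ formed by $Y_0$ and the glued disk, $F$ and the rotation define a holomorphic map $f\colon X_0\to\Chat$. In a suitable coordinate on the sphere, it has these properties.
\begin{enumerate}
\item[(M1)] We have $\Delta\subset X_0\subset\D$, where $\Delta=\phi(\D)$, the map $\phi$ is univalent, $\phi(0)=0$, and $f(\phi(\zeta))=\phi(e^{2\pi i\alpha}\zeta)$.
\item[(M2)] With $D=\phi(\{|\zeta|\le r_0\})$, we have $Y_{-1}=\Chat\sm D$ and $Y_0=X_0\sm D$. The map $f\colon Y_0\to Y_{-1}$ satisfies $(*)$ for a finite set $S\subset Y_{-1}$. We put $\nu=\#S$.
\item[(M3)] No point of $\partial\Delta$ has a neighborhood on which all iterates of $f$ are defined.
\end{enumerate}
Property (M3) is Montel's theorem, since $\partial\Delta$ corresponds to the chosen component of $\partial U$.

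From now on we work with this model. The letters $c,C$ denote positive constants that depend only on the model and may change from line to line.

\subsection{Uniform estimates in the hyperbolic metric}
For $N\ge0$, let $X_N$ be the component containing $0$ of the set
\[
\{z: f^j(z)\in X_0\text{ for }0\le j\le N\},
\]
and put $Y_N=X_N\sm D$. Then $\Delta\subset X_{N+1}\subset X_N$, and $Y_N$ is a component of $f^{-1}(Y_{N-1})$. We fix a closed invariant disk $D_1=\phi(\{|\zeta|\le r_1\})$ with $r_0<r_1<1$.

\begin{lemma}[No short loops]\label{lem:loops}
There is $r>0$ such that, for every $N\ge0$, all closed curves in $X_N$ of hyperbolic length less than $r$ are contractible.
\end{lemma}

\begin{proof}
Choose $r'>0$ smaller than all distances in $Y_{-1}$ between distinct points of $S$. We show by induction that loops in $Y_N$ of length less than $r'$ are contractible. This is clear for the disk $Y_{-1}$.

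Let $\gamma$ be such a loop in $Y_N$. By the Schwarz--Pick lemma, $f(\gamma)$ lies in an open ball of $Y_{N-1}$ of radius $r'/2$. The induction hypothesis makes this ball simply connected, and it contains at most one point of $S$. By $(*)$, the component of its preimage containing $\gamma$ is a simply connected subset of $Y_N$. This completes the induction.

Since $X_N\subset\D$, hyperbolic length in $X_N$ dominates Euclidean length. A sufficiently short loop that meets $D_1$ therefore lies in $\Delta$ and is contractible. Points outside $D_1$ are at a definite hyperbolic distance from $D$. So the density of $Y_N$ at these points is at most $C$ times that of $X_N$, and the first part applies to short loops avoiding $D_1$.
\end{proof}

\begin{lemma}[Growth of balls]\label{lem:growth}
Let $a(R)$ be the area of the hyperbolic ball in $X_N$ with center $0$ and radius $R$. Then $a(R')\ge e^{c(R'-R)}a(R)$ for $R'\ge R\ge1$, uniformly in $N$.
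\end{lemma}

\begin{proof}
For almost every $R$, the boundary of the ball has length $a'(R)$ and consists of finitely many disjoint Jordan curves. These are made of arcs of geodesic curvature $\coth R$, meeting at reflex angles. Add to the ball those components of its complement that are closed disks. The result is a planar domain with, say, $k$ boundary curves, and the Gauss--Bonnet formula gives
\[
a(R)\le a'(R)\coth R+2\pi(k-2).
\]
If $k\ge2$, none of these curves is contractible, so $k\le a'(R)/r$ by Lemma~\ref{lem:loops}. Hence $a\le Ca'$ almost everywhere on $[1,\infty)$.
\end{proof}

We use the following fact from \cite[Lemma~2.2]{DPU}; see also~\cite{Ye}. If $V$ is a hyperbolic domain, $E\subset V$ is finite and $W\subset V$ is a Borel set, then
\begin{equation}\label{eq:puncture}
\A_{V\sm E}(W\sm E)\le\A_V(W)+2\pi\,\#E.
\end{equation}

\begin{lemma}[Area of an injectivity set]\label{lem:area}
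Let $W$ be an open set with $D_1\subset W\subset X_N$. If $f^{N+1}$ is injective on $W$, then $\A_{X_N}(W)\le C(N+1)$.
\end{lemma}

\begin{proof}
The map $f\colon Y_j\sm f^{-1}(S)\to Y_{j-1}\sm S$ is a covering, hence a local isometry. If $f$ is injective on a Borel set $W'\subset Y_j$, then domain monotonicity and \eqref{eq:puncture} give
\[
\A_{Y_j}(W')\le\A_{Y_{j-1}}(f(W'))+2\pi\nu.
\]
Apply this $N+1$ times, starting from $W\sm D_1$. By injectivity, $f^{N+1}(W\sm D_1)$ avoids $D_1$. Therefore
\[
\A_{X_N}(W)\le\A_\Delta(D_1)+\A_{Y_{-1}}(\Chat\sm D_1)+2\pi\nu(N+1).\qedhere
\]
\end{proof}

\subsection{Non-Herman numbers}\label{SSec:Arith}
We may assume $0<\alpha<1$. Let $p_n/q_n$ be the convergents of $\alpha$. Put $\alpha_0=\alpha$, let $\alpha_{n+1}$ be the fractional part of $1/\alpha_n$, and set $\beta_{-1}=1$ and $\beta_n=\alpha_0\cdots\alpha_n$. Then
\[
\frac1{2q_{n+1}}<\beta_n=|q_n\alpha-p_n|<\frac1{q_{n+1}}.
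\]
The number $\alpha$ is a \emph{Brjuno number} if $B(\alpha):=\sum_{n\ge0}\beta_{n-1}\log(1/\alpha_n)$ is finite, or equivalently if $\sum q_n^{-1}\log q_{n+1}<\infty$. Define
\[
h_n(x)=\begin{cases}e^x,&x\le\log(1/\alpha_n),\\
\bigl(x-\log(1/\alpha_n)+1\bigr)/\alpha_n,&x\ge\log(1/\alpha_n).\end{cases}
\]
Yoccoz \cite[\S2.5]{Yoc02} proved that $\alpha\in\Her$ if and only if $\alpha$ is a Brjuno number and, for every $n$, there is $m\ge n$ with $h_{m-1}\circ\dots\circ h_n(0)\ge B(\alpha_m)$.

We call $n$ a \emph{Liouville level} if $\log q_{n+1}\ge(\log q_n)^4$.

\begin{lemma}[A reference sequence of depths]\label{lem:arith}
Let $\alpha\notin\Her$ be a Brjuno number. Then there are infinitely many Liouville levels. Moreover, there are positive numbers $u_n\to0$ and $\lambda_n$ such that, for consecutive Liouville levels $n<n'$ with $n$ large,
\[
\lambda_n\ge\tfrac12(\log q_n)^4,\qquad
e^{\lambda_n}\le\min\Bigl\{4q_{n+1}u_{n'},\,\frac{2q_{n+1}}{q_n}\Bigr\},\qquad
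u_n\le u_{n'}+\frac{2\lambda_n}{q_n}.
\]
\end{lemma}

\begin{proof}
By an \emph{orbit} we mean a sequence with $x_{m+1}=h_m(x_m)$. Each $h_m$ is increasing and convex, and $x+1\le h_m(x)\le e^x$. Also $B(\alpha_m)=\log(1/\alpha_m)+\alpha_mB(\alpha_{m+1})$, so convexity gives
\[
h_m(x)-B(\alpha_{m+1})\ge\bigl(x-B(\alpha_m)\bigr)/\alpha_m.
\]
Hence an orbit that once exceeds $B(\alpha_m)$ satisfies $x_m\ge\delta q_m$ from then on, for some $\delta>0$.

Since $\alpha\notin\Her$, there is $n_1$ and an orbit $(x_m)_{m\ge n_1}$ with $x_m\le B(\alpha_m)$ for all $m$. Let $(\tau_m)_{m\ge n_1}$ be the largest such orbit. Then $\tau_m\to\infty$. We claim that
\begin{equation}\label{eq:tau}
\tau_m\ge(\log q_m)^5\qquad\text{for all large }m.
\end{equation}
Fix $n_2$ with $\tau_{n_2}$ large, and let $(\tau_m^+)$ be the orbit with $\tau^+_{n_2}=\tau_{n_2}+1$. By maximality, $\tau_m^+\ge\delta q_m$ for large $m$. It suffices to show that $\log\tau^+_m\le\tau_m^{1/6}$ for all $m\ge n_2$. This holds for $m=n_2$. Assume it for $m$, and write $x=\tau_m$, $x^+=\tau_m^+$, $a=1/\alpha_m$ and $h=h_m$.

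If $x\le\log a$, then $\log h(x^+)\le x^+\le\exp(x^{1/6})\le e^{x/6}=h(x)^{1/6}$.

If $x\ge\log a$, put $R=h(x)/x$. Then $\log R\ge1/(2x)$. We also have $\log R\ge\frac12\log a$. This follows from $R\ge a(1-x^{-1}\log a)$ when $\log a\le x/2$, and from $R\ge a/x$ otherwise. Since $h(x^+)\le a(x^++1)$ and $x$ is large,
\[
\log h(x^+)\le\log x^++\log a+1/x\le x^{1/6}+4\log R\le(xR)^{1/6}=h(x)^{1/6}.
\]
This proves \eqref{eq:tau}.

Now put $u_n=\beta_{n-1}\tau_n$ and $\lambda_n=\min\{\tau_n,\log(1/\alpha_n)\}$. Then $u_n\le\beta_{n-1}B(\alpha_n)$, which is a tail of a convergent series. The definition of $h_n$ gives
\[
\tau_{n+1}\ge e^{\lambda_n},\qquad u_n\le u_{n+1}+\lambda_n/q_n.
\]
If $j$ is not a Liouville level, then $\lambda_j\le2(\log q_j)^4$. So if there is no Liouville level strictly between $n$ and $n'$, then
\[
u_{n+1}\le u_{n'}+C(\log q_{n+1})^4/q_{n+1}.
\]
On the other hand, $u_{n+1}\ge\tau_{n+1}/(2q_{n+1})$. By \eqref{eq:tau}, for large $n$ we obtain
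\[
u_{n'}\ge\tfrac12u_{n+1}\ge e^{\lambda_n}/(4q_{n+1}).
\]
As $u_{n'}\to0$, there must be infinitely many Liouville levels. When $n$ is one of them, the remaining inequalities follow from the last three displays, from \eqref{eq:tau}, and from $q_{n+1}/(2q_n)<1/\alpha_n<2q_{n+1}/q_n$.
\end{proof}

\section{Almost linearizing charts}\label{Sec:Charts}

In this section $\alpha$ is any irrational number, $n$ is a sufficiently large Liouville level, and
\[
q=q_n,\qquad Q=q_{n+1},\qquad \ell=\log q,\qquad G=f^q.
\]
Thus $Q\ge e^{\ell^4}$. Recall that $\dist(k\alpha,\Z)>1/(2q)$ for $0<k<q$, and that the points $k\alpha$, $0\le k<q$, cut $\R/\Z$ into arcs of length less than $2/q$.

A \emph{chart} is a map $\chi(w)=\tilde\chi(e^{2\pi iw})$ on an upper half-plane $\{\Im w>b\}$, where $\tilde\chi$ is univalent and $\tilde\chi(0)=0$. An example is $\Phi(w)=\phi(e^{2\pi iw})$. We refer to $\Im w$ as the \emph{height} of $w$ and of $e^{2\pi iw}$.

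\subsection{Construction of the charts}

\begin{proposition}[A chart at each Liouville level]\label{prop:chart}
There is a chart $\psi=\psi_n$ on $\{\Im w>-4/q\}$, with values in $X_q$ and $|\tilde\psi'(0)|\ge c$, that has the following properties.
\begin{enumerate}
\item[(a)] For $0\le k\le q$ and $\Im w>-3/q$,
\[
f^k(\psi(w))=\psi(T_k(w)),\qquad T_k(w)=w+k\alpha+e_k(w).
\]
Here $e_k$ is holomorphic and $1$-periodic, $|e_k|\le q^{-3}$, and $e_k\to0$ as $\Im w\to\infty$.
\item[(b)] If $\Im w\le1/q$, then $\psi(w)\notin D$.
\item[(c)] The function $v(w):=T_q(w)-w-p_n$ satisfies $\max_{\Im w=0}|v(w)|\ge e^{-2\ell^3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P\colon\D\to X_q$ be a universal covering with $P(0)=0$, and put $\Pi(w)=P(e^{2\pi iw})$. By the Schwarz lemma, $|P(\zeta)|\le|\zeta|$, $|P'(0)|\ge|\phi'(0)|$, and $D_1\subset P(\{|\zeta|\le r_1\})$. By Lemma~\ref{lem:loops}, $P$ is univalent on hyperbolic balls of radius $r/2$. Koebe's theorem gives $|P''/P'|\le C/(1-|\zeta|)$, and hence
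\begin{equation}\label{eq:Pder}
|P'(\zeta)|\ge c(1-|\zeta|)^C.
\end{equation}

Let $\widehat M(y)$ be the maximum of $|G\circ P-P|$ at height $y$. This function is nonincreasing, log-convex and at most $2$. On $D$ we have $|G-\id|\le C/Q$, so the three circles theorem gives $\widehat M(C/\ell)\le e^{-\ell^3}$ for a suitable $C$.

Let $T\ge16$ be a constant, to be fixed in Step~3. Let $s$ be the smallest number such that
\[
s\ge T/q\qquad\text{and}\qquad\widehat M(s)\le e^{-\ell^3},
\]
and put $s_1=s/\ell$. Then $s\to0$ as $n\to\infty$. Another application of the three circles theorem gives $\widehat M(s_1/2)\le2e^{-\ell^2/2}$. Write $\varepsilon=e^{-\ell^2/4}$.

\smallskip
\emph{Step 1: lifting the iterates.}
By \eqref{eq:Pder} and Koebe's theorem, at heights above $s_1/2$ we can write $G\circ P=P\circ F_q$, where $F_q$ is holomorphic, $F_q(0)=0$ and $|F_q(\zeta)/\zeta-1|\le\varepsilon$. In particular, $F_q$ is injective at heights above $s_1$.

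Let $W(y)$ be the image under $P$ of the disk of points of height greater than $y$. We claim that $G$ is injective on $W(s_1)$. Indeed, two points with the same image are at distance at most $2\widehat M(s_1)$. They therefore have lifts within $\varepsilon$ of each other, and near these lifts both $P$ and $F_q$ are injective. Since $G(W(2s_1))\subset W(s_1)$, it follows that
\begin{equation}\label{eq:inj}
f^{2q}\text{ is injective on }W(2s_1).
\end{equation}

Both $W(s_1)$ and $G(W(s_1))$ lie in $X_q$. Hence $f^j(W(s_1))\subset X_q$ for $0\le j\le q$, and $f^j\circ P=P\circ F_j$ at heights above $s_1$, with $F_j(0)=0$. By the Schwarz lemma, $F_j$ lowers heights by at most $s_1$. At heights above $2s_1$ we have $F_q=F_{q-j}\circ F_j$. So in that region $F_j$ is injective, and it raises heights by at most $s_1+\varepsilon$.

We now write $F_j$ in the coordinate $w$, normalized by $F_j(w)-w\to j\alpha$ as $\Im w\to\infty$. Then $F_q(w)=w+p_n+O(\varepsilon)$, and $|\Im F_j(w)-\Im w|\le2s_1$ for $\Im w>2s_1$. The gradient estimate for bounded harmonic functions gives
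\[
F_j'(w)=1+O(1/\ell)\qquad(\Im w>s/10).
\]

\smallskip
\emph{Step 2: averaging.}
For $\Im w>s/10$, put
\[
Z(w)=\frac1q\sum_{j=0}^{q-1}\bigl(F_j(w)-j\alpha\bigr).
\]
Then $Z(w+1)=Z(w)+1$, $Z'=1+O(1/\ell)$ and $|\Im Z(w)-\Im w|\le2s_1$. So $Z$ is univalent, and its image contains $\{\Im w>s/9\}$.

The composition $F_j\circ F_k$ equals $F_{j+k}$ if $j+k<q$, and $F_{j+k-q}\circ F_q$ otherwise. Since $|q\alpha-p_n|\le\varepsilon$, this yields
\begin{equation}\label{eq:Z}
Z(F_k(w))=Z(w)+k\alpha+O(\varepsilon)\qquad(0\le k\le q,\ \Im w>s/8).
\end{equation}

\smallskip
\emph{Step 3: $P$ is injective at heights above $s/5$.}
Suppose not, and choose a nontrivial deck transformation $\gamma$ that moves $0$ the least. Let $w_1$ and $w_2$ represent the hyperbolic midpoints of $[0,\gamma^{-1}(0)]$ and $[0,\gamma(0)]$. They have a common height $y\ge s/5$, and $y\le C$ by Lemma~\ref{lem:loops}. The map $\gamma$ sends the inward direction at the first midpoint to the outward direction at the second. So in the coordinate $w$ we have $\gamma(w_1)=w_2$ and $\gamma'(w_1)=-1$.

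Fix a small constant $c_0>0$, and take $T\ge10/c_0$. There is $k<q$ such that the fractional part $\theta$ of $k\alpha$ lies in $[c_0y,2c_0y]$. By \eqref{eq:Z}, modulo $\Z$,
\[
F_k(w_i)=w_i+\theta(1+o(1)),\qquad
\gamma(F_k(w_1))=w_2-\theta\bigl(1+O(c_0)+o(1)\bigr).
\]
Thus $F_k(w_2)$ and $\gamma(F_k(w_1))$ are distinct points within hyperbolic distance $O(c_0)$ of $w_2$. But $\Pi$ maps both to $f^k(\Pi(w_1))$. For small $c_0$, this contradicts Lemma~\ref{lem:loops}.

\smallskip
\emph{Step 4: $s>T/q$.}
Suppose that $s=T/q$. By Step~3, $W(s)$ is an embedded ball in $X_q$, of area at least $cq$. The set $W(2s_1)$ is a concentric ball whose radius is larger by $\log\ell-O(1)$. By Lemma~\ref{lem:growth}, its area is at least $cq\ell^c$. By \eqref{eq:inj} and Lemma~\ref{lem:area}, its area is at most $Cq$. This is impossible for large $n$. Hence $s>T/q$, and so $\widehat M(s)=e^{-\ell^3}$.

\smallskip
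Now define
\[
\psi(w)=\Pi\bigl(Z^{-1}(w+is/2)\bigr),\qquad\Im w>-4/q.
\]
This is a chart by Step~3, and $|\tilde\psi'(0)|=|P'(0)|e^{-\pi s}\ge c$. Property (a) is \eqref{eq:Z}. Property (b) follows from Step~3, since $s\to0$ and $D\subset P(\{|\zeta|\le r_1\})$.

The curve $\psi(\R)$ surrounds $W(s)$. By the maximum principle, $|G-\id|\ge e^{-\ell^3}$ at some point of this curve. Since $G(\psi(w))=\psi(w+v(w))$, and $|\psi'|\le Cq$ near $\R$, we obtain (c).
\end{proof}

\subsection{The displacement cannot decay too fast}
Put $M(y)=\max_{\Im w=y}|v(w)|$, and note that $|v|\le2q^{-3}$.

\begin{lemma}[Rate of decay]\label{lem:decay}
For all $y\ge0$, we have $M(y)\ge\exp(-2\ell^3-Cqy)$.
\end{lemma}

\begin{proof}
The function $\log M$ is convex and nonincreasing. Let $-\mu(y)$ be its right derivative. By Proposition~\ref{prop:chart}(c), it suffices to show that $\mu(0)\le Cq$. Suppose that $\mu(0)/q\to\infty$ along a sequence of Liouville levels. All limits below are taken along this sequence.

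\smallskip
\emph{An exponential model.}
Choose $R\to\infty$ with $R^2=o(\mu(0)/q)$. Put $y_0=0$ and $y_{i+1}=y_i-2R/\mu(y_i)$. As long as $\mu(y_{i+1})>(1+1/R)\mu(y_i)$, the total descent is at most $2R(R+1)/\mu(0)=o(1/q)$. Since $\mu$ is bounded on $[-1/q,0]$, this inequality fails for a first $i$. With $\mu_*=\mu(y_i)$, we obtain an interval in $[-1/q,0]$, of length $2R/\mu_*$, on which $\mu_*\le\mu\le(1+1/R)\mu_*$.

Let $w_*$ maximize $|v|$ on the horizontal line whose height is the midpoint of this interval. Put $V(u)=v(w_*+u/\mu_*)/v(w_*)$. Then $V(0)=1$ and
\[
|V(u)|\le\exp\bigl(-\Im u+|\Im u|/R\bigr)\qquad(|\Im u|\le R).
\]
By Montel's and Liouville's theorems, $V(u)\to e^{iu}$ locally uniformly.

In the coordinate $u$, the map $G$ is $u\mapsto u+\eta V(u)$, where $\eta=\mu_*v(w_*)$. Since $\eta V'(0)=v'(w_*)=O(q^{-2})$, we have $\eta\to0$. Let $m=\lceil1/|\eta|\rceil$. By Koebe's theorem, the maps $u\mapsto\psi(w_*+u/\mu_*)$ converge to the identity after an affine normalization. Put $x=iu+it$, with $t\in[0,2\pi)$ chosen so that $i\eta e^{-it}<0$. We conclude that there is an affine coordinate $x$ on the dynamical plane in which
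\[
G(x)=x-\frac{e^x+o(1)}{m}\qquad\text{locally uniformly.}
\]
A bounded set of values of $x$ corresponds to values of $w$ within $o(1/q)$ of $w_*$. In particular, it avoids $D$.

By the convergence of Euler's method, the iterates $G^{\lfloor tm\rfloor}$ converge, together with their derivatives, to the flow $x(t)$ given by $e^{-x(t)}=e^{-x(0)}+t$. The convergence is uniform near any compact family of trajectories.

\smallskip
\emph{Each attracting direction captures a singular orbit.}
For $b=0,\dots,\nu$, let $x_b=2\pi ib$, and let $B_b$ be the disk of radius $1$ about $x_b-\log31$. We have
\[
G^{30m}(x_b)\to x_b-\log31,\qquad(G^{30m})'(x_b)\to1/31.
\]
We claim that $B_b$ contains a point $f^j(\sigma)$ with $\sigma\in S$ and $0\le j<30mq$. Otherwise, by (M2), there is a univalent branch of $G^{-30m}$ on $B_b$, with values in $Y_0\subset\C$, that sends $G^{30m}(x_b)$ to $x_b$. Since $31/4>2\pi$, Koebe's one-quarter theorem shows that its image contains $x_b+2\pi i$. But $G^{30m}(x_b+2\pi i)\notin B_b$. This proves the claim.

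There are $\nu+1$ disks, so one singular value $\sigma$ serves two of them. Say $f^j(\sigma)\in B_b$ and $f^{j'}(\sigma)\in B_{b'}$, where $b\ne b'$ and $j\le j'<30mq$. Write $j'-j=aq+k$ with $0\le k<q$, and put $z=G^a(f^j(\sigma))$.

For $0\le t\le30$, the flow keeps $B_b$ in a bounded part of the strip $|\Im x-2\pi b|<1$. Hence $z$ lies in a bounded part of the strip $|\Im x-2\pi b|<2$, and $z\notin B_{b'}$. Since $f^k(z)\in B_{b'}$, we have $k\ne0$. However, both $z$ and $f^k(z)$ have $w$-coordinate within $o(1/q)$ of $w_*$. By Proposition~\ref{prop:chart}(a), this forces $\dist(k\alpha,\Z)=o(1/q)$, a contradiction.
\end{proof}

\begin{lemma}[Small displacement implies depth]\label{lem:deep}
There is a constant $C_1$ with the following property. Let $y\ge0$, and let $\gamma$ be a path in $X_q$ that starts at $0$ and on which $|G-\id|\le\delta$. If
\[
\log(1/\delta)>C_1(\ell^3+qy),
\]
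then $\gamma$ lies in $\psi(\{\Im w>y\})\cup\{0\}$.
\end{lemma}

\begin{proof}
Suppose that $\gamma$ leaves this set. Then part of $\gamma$ is the image under $\psi$ of a path $\gamma'$ that lies in the strip $y\le\Im w\le y+20/q$ and joins its two sides. Koebe's theorem gives $|\psi'|\ge ce^{-2\pi y}/q$ on this strip. Hence
\[
|v|\le\delta':=Cqe^{2\pi y}\delta\qquad\text{on }\gamma'.
\]
The maps $T_k$ and $T_q$ commute, so $v(T_k(w))=T_k(w+v(w))-T_k(w)$. It follows that $|v|\le2\delta'$ on all the paths $T_k(\gamma')+j$, where $0\le k<q$ and $j\in\Z$.

Let $\Im w=y+10/q$. One of these paths passes within $3/q$ of $w$ and leaves the disk of radius $9/q$ about $w$. On this disk, $|v|\le1$. Beurling's projection theorem \cite[Chapter~III]{GM} and the two-constants theorem give $|v(w)|\le(2\delta')^c$. Thus $M(y+10/q)\le(2\delta')^c$. Comparing with Lemma~\ref{lem:decay}, we get $\log(1/\delta)\le C(\ell^3+qy)$. It remains to take $C_1$ to be this constant.
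\end{proof}

\subsection{Changes of coordinates}
The next proposition is the heart of the argument. The same logarithm bounds the inward motion from below and the stretching from above.

\begin{proposition}[Inward motion and stretching]\label{prop:change}
There are constants $c_1\in(0,1)$ and $C_2,C_3\ge1$ with the following property. Let $\chi$ be $\Phi$, or $\psi_{n'}$ for a Liouville level $n'>n$. On the half-plane
\begin{equation}\label{eq:halfplane}
Q\Im w\ge\exp(C_2\ell^3)
\end{equation}
we have $\chi=\psi_n\circ\iota$, where $E=\iota-\id$ is holomorphic, bounded and $1$-periodic. Moreover, on this half-plane,
\begin{align}
\Im E(w)&\ge\frac{c_1}{q}\log\min\{Q\Im w,\;Q/q\},\label{eq:lower}\\
|E(w_1)-E(w_2)|&\le\frac{C_3}{q}\log\bigl(2+\min\{Q|w_1-w_2|,\;Q/q\}\bigr).\label{eq:upper}
\end{align}
\end{proposition}

\begin{proof}
In both cases, $\chi$ maps the upper half-plane into $X_q\subset\D$. For $0\le k\le q$ we have $f^k\circ\chi=\chi\circ T_k'$, where $|T'_k(w)-w-k\alpha|\le Q^{-3}$. As $|\chi'(w)|\le1/\Im w$ and $|q\alpha-p_n|<1/Q$, it follows that
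\[
|G-\id|\le4/t\qquad\text{on }\chi(\{\Im w\ge t/Q\}),\quad t\ge4.
\]
Let $t\ge\frac12\exp(C_2\ell^3)$, with $C_2$ large. Lemma~\ref{lem:deep} shows that
\[
\chi(\{\Im w\ge t/Q\})\subset\psi(\{\Im w>c\,q^{-1}\log t\}).
\]
So $\iota$ is defined for $Q\Im w\ge\frac12\exp(C_2\ell^3)$. It is injective, and $E$ is $1$-periodic with a finite limit as $\Im w\to\infty$.

If also $t\le Q/q$, then $\Im E\ge(c\log t-1)/q$ on the line $\Im w=t/Q$. By the minimum principle, the same holds above this line. This gives \eqref{eq:lower}.

To prove \eqref{eq:upper}, we use the relation $\iota\circ T_k'=T_k\circ\iota$. Let $w$ satisfy \eqref{eq:halfplane}, with $y=\Im w\le1/(2q)$, and take $k=q_{n-1}$. The point $T'_k(w)$ does not lie in the disk of radius $y/2$ about $w$, even modulo $\Z$. By Koebe's theorem, the image of this disk under $\iota$ contains the disk of radius $y|\iota'(w)|/8$ about $\iota(w)$. But $T_k(\iota(w))$ lies within $2/q$ of $\iota(w)$ modulo $\Z$. Injectivity now gives $y|\iota'(w)|\le16/q$, and therefore
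\begin{equation}\label{eq:bloch}
|E'(w)|\le\frac{C}{q\Im w}.
\end{equation}

In particular, $|E'|\le C$ near the line $\Im w=1/(4q)$. We also have $E(T'_k(w))=E(w)+O(q^{-3})$ for $0\le k<q$. Modulo $\Z$, the points $T_k'(w)$ come within $3/q$ of every point at the height of $w$. So the oscillation of $E$ on this line is at most $C/q$. By the maximum principle, the same bound holds on the half-plane above the line. Cauchy's estimate then extends \eqref{eq:bloch} to all heights in \eqref{eq:halfplane}.

Given $w_1,w_2$, let $d=\min\{|w_1-w_2|,1/(4q)\}$. Move each point vertically to height $d$, unless it is already higher. By \eqref{eq:bloch}, this changes $E$ by at most $Cq^{-1}\log(2+Qd)$. The values of $E$ at the two new points differ by at most $C/q$. This follows from \eqref{eq:bloch} if $d<1/(4q)$, and from the oscillation bound otherwise. We obtain \eqref{eq:upper}.
\end{proof}

\section{Proof of Main Theorem~\ref{thm:A}}\label{Sec:A}

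We keep the model of Subsection~\ref{SSec:Model}. To apply Lemma~\ref{lem:arith}, we need to know that $\alpha$ is a Brjuno number. For polynomials, this is the theorem of~\cite{DLZ}. In our setting it follows from \eqref{eq:lower}.

\begin{lemma}[The Brjuno sum converges]\label{lem:brjuno}
The number $\alpha$ is a Brjuno number.
\end{lemma}

\begin{proof}
Letting $\Im w\to\infty$ in \eqref{eq:lower} gives
\[
\log|\tilde\psi_n'(0)|\ge\log|\tilde\chi'(0)|+\frac{2\pi c_1}{q_n}\log\frac{q_{n+1}}{q_n}.
\]
Apply this along any finite decreasing sequence of large Liouville levels, starting with $\chi=\Phi$. Since $|\tilde\psi_n'(0)|\le1$, the sum of $q_n^{-1}\log q_{n+1}$ over the Liouville levels is finite. The other levels contribute at most $\sum q_n^{-1}(\log q_n)^4<\infty$.
\end{proof}

From now on $\alpha\notin\Her$, and $u_n,\lambda_n$ are given by Lemma~\ref{lem:arith}. Put
\[
\kappa=c_1/4,\qquad K=2C_3/c_1.
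\]
By a \emph{level} we now mean a Liouville level $n\ge n_0$, where $n_0$ is large in terms of all the constants. Let $\Omega_n=\psi_n(\{\Im w>0\})\cup\{0\}$. This is a simply connected subdomain of $X_{q_n}$.

\begin{lemma}[The rotation domain lies deep in every chart]\label{lem:depth}
For every level $n$, we have $\Delta\sm\{0\}\subset\psi_n(\{\Im w\ge\kappa u_n\})$.
\end{lemma}

\begin{proof}
Let $\Im w>0$, and choose a level $N>n$ with $\kappa u_N\le\Im w$. Put $w^{(N)}=w$, and use the chart $\Phi$ at level $N$ in place of $\psi_N$. By downward induction over the levels $j<N$, we define points $w^{(j)}$ with
\[
\psi_j(w^{(j)})=\Phi(w)\qquad\text{and}\qquad\Im w^{(j)}\ge\kappa u_j.
\]

Let $j<j'$ be consecutive levels, put $q=q_j$ and $Q=q_{j+1}$, and assume $\Im w^{(j')}\ge\kappa u_{j'}$. By Lemma~\ref{lem:arith},
\begin{equation}\label{eq:big}
\log\min\{Q\kappa u_{j'},\,Q/q\}\ge\lambda_j-\log(4/\kappa)\ge\tfrac12\lambda_j\ge\tfrac14(\log q)^4.
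\end{equation}
In particular, $w^{(j')}$ satisfies \eqref{eq:halfplane}, and we may put $w^{(j)}=\iota(w^{(j')})$. By \eqref{eq:lower}, \eqref{eq:big} and Lemma~\ref{lem:arith},
\[
\Im w^{(j)}\ge\kappa u_{j'}+\frac{c_1\lambda_j}{2q}
=\kappa\Bigl(u_{j'}+\frac{2\lambda_j}{q}\Bigr)\ge\kappa u_j.\qedhere
\]
\end{proof}

For $s\ge0$ and a level $n$, define
\[
y_n(s)=\inf\bigl\{\Im\psi_n^{-1}(\Phi(w)):\Im w>s\bigr\}.
\]
Then $y_n(s)$ decreases to $y_n(0)\ge\kappa u_n>0$ as $s\downarrow0$. The infimum is taken over all horizontal positions. This is what allows us to compare a small set with parts of $\Delta$ far away from it.

\begin{lemma}[Bounded hyperbolic diameter]\label{lem:diam}
For every level $n$ there is $s>0$ with the following property. If $w_1,w_2$ lie in the upper half-plane and $|w_1-w_2|\le s$, then the hyperbolic distance in $\Omega_n$ between $\Phi(w_1)$ and $\Phi(w_2)$ is at most $2K$.
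\end{lemma}

\begin{proof}
Choose $s>0$ with $y_n(s)\le2y_n(0)$. Given $w_1$ and $w_2$, choose a level $N>n$ with
\[
\kappa u_N\le\min\{s,\Im w_1,\Im w_2\}.
\]
Define $w_1^{(j)}$ and $w_2^{(j)}$ as in the previous proof, and let $d_j=|w_1^{(j)}-w_2^{(j)}|$. Put $y_N=s$, and $y_j=y_j(s)$ for $j<N$. We show by downward induction that $d_j\le Ky_j$. This is true for $j=N$.

Let $j<j'$ be consecutive levels, with $q=q_j$ and $Q=q_{j+1}$, and assume $d_{j'}\le Ky_{j'}$. Put
\[
\Lambda=\log\min\{Qy_{j'},\,Q/q\}.
\]
Since $y_{j'}\ge\kappa u_{j'}$, inequality \eqref{eq:big} gives $\Lambda\ge\log(3K)$. Applying \eqref{eq:lower} to all points that occur in the infimum, we get
\[
y_j\ge y_{j'}+c_1\Lambda/q.
\]
On the other hand, \eqref{eq:upper} gives
\[
d_j\le d_{j'}+\frac{C_3}{q}\log\bigl(2+Ke^\Lambda\bigr)
\le Ky_{j'}+\frac{2C_3\Lambda}{q}
=K\Bigl(y_{j'}+\frac{c_1\Lambda}{q}\Bigr)\le Ky_j.
\]
This completes the induction.

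Thus $w_1^{(n)}$ and $w_2^{(n)}$ have height at least $y_n(0)$, and their Euclidean distance is at most $2Ky_n(0)$. Their hyperbolic distance in the upper half-plane is therefore at most $2K$. The Schwarz--Pick lemma applied to $\psi_n$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By (M3), the functions $\dist(\cdot,\C\sm X_N)$ decrease to $0$ pointwise on $\partial\Delta$. By Dini's theorem,
\[
\delta_n:=\max_{z\in\partial\Delta}\dist(z,\C\sm X_{q_n})\longrightarrow0.
\]

Fix a level $n$ and a point $x\in\R$. If $w_1,w_2$ are close enough to $x$, then $\dist(\Phi(w_1),\partial\Delta)\le\delta_n$. Since $\Omega_n\subset X_{q_n}$, it follows that $\dist(\Phi(w_1),\partial\Omega_n)\le2\delta_n$. By Lemma~\ref{lem:diam} and Koebe's theorem,
\[
|\Phi(w_1)-\Phi(w_2)|\le C\delta_n,
\]
with $C$ independent of $n$. There are infinitely many levels, so $\Phi$ has a limit at $x$. Hence $\phi$ extends continuously to $\overline\D$.

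By Lemma~\ref{lem:depth}, $\overline\Delta$ is a compact subset of $\Omega_n$. By Proposition~\ref{prop:chart}(a), $f$ is defined and injective on $\Omega_n$. In particular, the relation $f(\phi(\zeta))=\phi(e^{2\pi i\alpha}\zeta)$ persists on $\partial\D$.

Suppose that $\phi(a)=\phi(b)$ with $a,b\in\partial\D$. Applying the iterates of $f$, we find that $\phi(\zeta)=\phi(\zeta b/a)$ on a dense subset of $\partial\D$. By the maximum principle, this identity holds in $\D$, and so $a=b$. Thus $\partial\Delta$ is a Jordan curve, on which $\phi$ conjugates the rotation to $f$.

Near $\partial\Delta$, the model is conformally conjugate to $g^p$ near the chosen component of $\partial U$. This proves the assertions about that component. Finally, if $g$ is transcendental, then $g^p$ is not defined at $\infty$. So $\infty\notin\overline U$, and $U$ is bounded.
\end{proof}

\section{Proof of Main Theorem~\ref{thm:B}}\label{Sec:B}

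\begin{proof}[Proof of Theorem~\ref{thm:B}]
The implication (1)$\Rightarrow$(2) is part of Theorem~\ref{thm:A}.

For the converse, let $\alpha\in\Her$ and $g(z)=e^{2\pi i\alpha}(e^z-1)$. This function has one finite singular value. Since $\alpha$ is a Brjuno number, $g$ has a Siegel disk $U$ about $0$. The disk $U$ is unbounded by a theorem of Herman~\cite{Her85}; see also~\cite{Rem}. Herman's theorem was stated for Diophantine numbers, but its proof uses only the linearization of analytic circle diffeomorphisms, that is, the defining property of $\Her$.

Suppose that $U$ is a Jordan domain in $\Chat$. Its linearizing map $\phi$ then extends to a homeomorphism $\overline\D\to\overline U$, and $\phi(a)=\infty$ for exactly one $a\in\partial\D$. The point $z=\phi(e^{-2\pi i\alpha}a)$ is finite. By continuity, $g(z)=\phi(a)=\infty$, which is impossible for an entire function. So (2) fails.
\end{proof}

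\end{document}
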